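\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\hS}{\hat{S}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\divi}{div}

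\begin{document}
\title{Foliations and webs invariant by superattracting germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a germ of singular distribution on $(\C^n,0)$ is preserved by a finite
superattracting map if and only if it is a toric foliation in suitable analytic coordinates.
A finite superattracting map preserving a non-degenerate web has an iterate which is a finite
quotient of a power map. We also prove that foliations preserved by int-amplified endomorphisms
of projective varieties are log canonical.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Few singularities admit a finite self-map which is not invertible. Wahl~\cite{Wa} proved that a
normal surface singularity with this property is log canonical, see also~\cite{Fa}. His theorem was
extended to higher dimensions by Boucksom-de Fernex-Favre~\cite{BdFF} and
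Broustet-H\"oring~\cite{BH1}. This paper deals with the same problem for singular foliations and webs.

The global question on projective surfaces was answered by Dabija-Jonsson~\cite{DJ,DJ2} and
Favre-Pereira~\cite{FP1,FP2}, and the transverse structure of codimension one foliations with
rational endomorphisms is studied in~\cite{LPRT}. These works rely on projective geometry, and we
know of no local classification, even in dimension two. We give one for superattracting maps, in
every dimension and codimension.

\subsection{Terminology}
A holomorphic self-map $f$ of a normal analytic germ $(Y,0)$ is \emph{finite} if $f^{-1}(0)=\{0\}$.
It is \emph{superattracting} if it acts nilpotently on the Zariski tangent space at $0$. An example
is the \emph{power map} $[\ell]$, $\ell\ge2$, of a normal affine toric variety at a torus-fixed
point. This is the extension of the map $t\mapsto t^\ell$ of the torus.

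A \emph{distribution} $\cD$ on a normal space $X$ of dimension $n$ is a saturated coherent subsheaf
$T\cD$ of the tangent sheaf, of rank $0<r<n$. It is a \emph{foliation} if $T\cD$ is closed under the
Lie bracket. We write $N^*\cD$ for the sheaf of $1$-forms annihilating $T\cD$, and we say that $f$
\emph{preserves} $\cD$ if $f^*N^*\cD\subset N^*\cD$. A distribution on $(\C^n,0)$ is a
\emph{toric foliation} if, in some analytic coordinates $(x,u)\in\C^m\times\C^{n-m}$, the module
$T\cD$ has a basis of the form
\begin{equation}\label{E:toric}
\frac{\partial}{\partial u_1},\ \dots,\ \frac{\partial}{\partial u_{n-m}},\qquad
\xi_a=\sum_{i=1}^m\lambda_{ai}\,x_i\frac{\partial}{\partial x_i}\quad(1\le a\le l),
\qquad\lambda_{ai}\in\C .
\end{equation}
Either family may be empty, and the $\lambda_{ai}$ need not be rational.

A \emph{$k$-web} $\cW$ on $(\C^n,0)$, $n\ge2$, is given by a germ of symmetric form
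$\varpi\in\mathrm{Sym}^k\Omega^1$ which, near a general point, is a product of $k$ pairwise
non-proportional $1$-forms. We do not require these forms to be integrable. The web is preserved by
$f$ if $f^*\varpi$ is proportional to $\varpi$. It is \emph{non-degenerate} if one can choose $n+1$
factors any $n$ of which are independent. For $n=2$ this just means $k\ge3$.

An endomorphism $f$ of a projective variety is \emph{int-amplified}~\cite{Me} if $f^*H-H$ is ample
for some ample divisor $H$. Polarized endomorphisms are int-amplified. Let $K_\cD$ be the divisor
class of $(\det T\cD)^*$, and suppose it is $\Q$-Cartier. For a birational morphism
$\mu:X'\to X$ write $K_{\mu^*\cD}=\mu^*K_\cD+\sum a(E)E$. Put $\iota(E)=0$ if $\mu^*\cD$ is tangent
to $E$, and $\iota(E)=1$ otherwise. Following~\cite{McQ}, $\cD$ is \emph{log canonical} if
$a(E)\ge-\iota(E)$ for every prime divisor $E$ over $X$.

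\subsection{Main results}
The first theorem lists all distributions which have a finite superattracting symmetry.

\begin{THM}\label{T:A}
A germ of distribution $\cD$ on $(\C^n,0)$ is preserved by some finite superattracting germ if and
only if it is a toric foliation.

If $f$ is such a germ, the coordinates in \eqref{E:toric} can be chosen so that
$f(x,u)=(g(x),\psi(x,u))$ and
\[
g(t\cdot x)=\vartheta(t)\cdot g(x)\qquad(t\in\T),
\]
where $\T$ is a subtorus of $(\C^*)^m$ whose Lie algebra contains the $\xi_a$, and
$\vartheta:\T\to\T$ is an isogeny.
\end{THM}

Nothing is assumed on the singular set of $\cD$. Integrability and freeness of $T\cD$ are part of the
conclusion, and the normal form is convergent. In rank one the theorem gives a linearization result
with no arithmetic condition on the eigenvalues.

\begin{COR}\label{C:B}
Let $\xi$ be a germ of holomorphic vector field on $(\C^n,0)$, $n\ge 2$, which vanishes at $0$ and on
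no hypersurface. If the foliation of $\xi$ is preserved by a finite superattracting germ, then the
product of $\xi$ by some unit is analytically conjugate to a diagonal linear vector field.
\end{COR}

Webs constrain the map much more. The next statement is a local counterpart, in all dimensions, of
the theorem of Favre-Pereira~\cite[Theorem~A]{FP2} that a rational surface map of positive algebraic
entropy preserving a $k$-web with $k\ge3$ is Latt\`es-like.

\begin{THM}\label{T:C}
Let $f$ be a finite superattracting germ of $(\C^n,0)$ preserving a non-degenerate web $\cW$. Then
there are a normal affine toric variety $Y$ of dimension $n$ with a torus-fixed point $0$, a finite
map $\pi:(Y,0)\to(\C^n,0)$, and integers $N\ge1$, $\ell\ge2$ such that
\[
f^N\circ\pi=\pi\circ[\ell].
\]
Moreover $\pi^*\cW$ is defined by a product of torus-invariant $1$-forms.
\end{THM}

Two steps in the proof of Theorem~\ref{T:A} also apply at every point of a projective variety. They
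give a foliated version of the theorem of Broustet-H\"oring~\cite{BH1}.

\begin{THM}\label{T:D}
Let $f$ be an int-amplified endomorphism of a normal complex projective variety $X$, and let $\cD$ be
a distribution preserved by $f$.
\begin{enumerate}
\item If $K_\cD$ is $\Q$-Cartier, then $\cD$ is log canonical.
\item If $X$ is smooth, then $T\cD$ is locally free.
\end{enumerate}
\end{THM}

We do not know whether $\cD$ is locally toric in case (2).

\smallskip

The closest local result known to us is due to Buff-Epstein-Koch~\cite{BEK}. A superattracting germ is
in general not conjugate to its terms of lowest degree~\cite{HP}. For the germs they call adapted,
they show that such a conjugacy exists exactly when there are commuting vector fields $\xi_j$, with
prescribed linear parts adding up to the radial field, such that $Df\cdot\xi_j=k_j\,\xi_j\circ f$.
In Theorem~\ref{T:A} the vector fields have to be constructed, nothing is known in advance about their
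linear parts, and small divisors do occur. Let us also mention that a totally invariant hypersurface
gives rise to an invariant foliation. For recent work on totally invariant subvarieties we refer
to~\cite{BH2,LM,MY}.

Several of our tools come from earlier work. Lemma~\ref{L:dicho} extends the ramification computation
of~\cite[Proposition~2.1]{FP1}. The splitting of a web on a Galois cover, and the observation that a
map fixing enough directions acts as a homothety, are taken from~\cite[\S3.1 and
Proposition~4.1]{FP2}. Playing the trace of differential forms against a vanishing theorem is the
method of Kawakami-Totaro~\cite{KT}, used for contracting maps in~\cite{KWY}. The valuative study of
singularities with endomorphisms comes from~\cite{Fa,BdFF}.

\subsection{Outline of the paper}
Section~\ref{S:basics} gathers general facts on superattracting germs. The most useful one says that
a given function cannot be large on all the preimages of a valuation (Lemma~\ref{L:key}). In
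Section~\ref{S:effect} we study how finite maps act on distributions, and we deduce that an invariant
distribution has a free tangent module. In Section~\ref{S:fields} we show that the vector fields
compatible with $f$ form the Lie algebra of a torus.

Theorems~\ref{T:A}, \ref{T:C} and~\ref{T:D} are proved in Sections~\ref{S:A}, \ref{S:C}
and~\ref{S:D}. The examples of Section~\ref{S:ex} show that the hypotheses are needed.

\section{Basics on superattracting germs}\label{S:basics}

Let $f$ be a finite superattracting self-map of a normal germ $(Y,0)$ of positive dimension. We
denote by $S$ the local ring of $Y$, by $\hS$ its completion, which is again a normal domain, and by
$\fm$ the maximal ideal of either ring. We put $\ord(a)=\sup\{k\mid a\in\fm^k\}$. When $Y=\C^n$ we
write $R$ for $S$ and $K$ for its fraction field.

The letter $\ph$ stands for the pull-back by $f$, on functions and on forms. It is a finite injective
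endomorphism of $S$ and of $\hS$, and it is flat when $Y$ is smooth. Some power of $\ph$ maps $\fm$
into $\fm^2$, so that
\[
\ph^j(\fm)\subset\fm^{\nu_j}\quad\text{with }\nu_j\to\infty .
\]

\subsection{Functions and modules}
In this subsection $Y=\C^n$.

\begin{lemma}\label{L:poles}
Let $a\in K$. If there is $b\in R\setminus\{0\}$ with $b\,\ph^j(a)\in R$ for all $j$, then $a\in R$.
If $\ph(a)=a$, then $a$ is constant.
\end{lemma}

\begin{proof}
Write $a=a_1/a_2$ with $a_1,a_2\in R$ coprime. As $f$ is finite, $\ph^j(a_1)$ and $\ph^j(a_2)$ are
coprime, so $\ph^j(a_2)$ divides $b$. Its order is therefore bounded, and $a_2$ is a unit. If
$\ph(a)=a$ we can take $b=a_2$, and then $a-a(0)\in\bigcap_j\fm^{\nu_j}=0$.
\end{proof}

The next lemma follows from B\"ottcher's classical limit argument.

\begin{lemma}\label{L:stable}
Let $M$ be a free $R$-module of finite rank, and let $\ph:M\to M$ be an additive map with
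$\ph(as)=\ph(a)\ph(s)$ for $a\in R$, $s\in M$. There is a complex subspace $V\subset M$ which injects
into $M/\fm M$, such that $\ph(V)=V$ and $\ph$ is nilpotent on $M/(\fm M+V)$.
\end{lemma}

\begin{proof}
Write $M/\fm M=E_0\oplus E_1$, where $\ph$ is nilpotent on $E_0$ and induces an automorphism $B$ of
$E_1$. Choose a linear lift $\sigma:E_1\to M$ and put $\sigma_j=\ph^j\sigma B^{-j}$. Then
\[
\sigma_{j+1}-\sigma_j=\ph^j(\ph\sigma B^{-1}-\sigma)B^{-j},
\]
and $\ph\sigma B^{-1}-\sigma$ takes its values in $\fm M$. Fix a basis of $M$ and a small forward
invariant neighborhood of $0$. On this neighborhood the images of the basis under $\ph^j$ grow at
most exponentially, while $a\circ f^j$ tends to $0$ faster than any exponential when $a\in\fm$. Hence
$\sigma_j$ converges uniformly to a lift $\sigma_\infty$ with $\ph\sigma_\infty=\sigma_\infty B$. We
take $V=\sigma_\infty(E_1)$.
\end{proof}

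\subsection{Preimages of valuations}
Let $v$ be a divisorial valuation of $\Frac\hS$ centered at $\fm$. By Izumi's theorem~\cite{Re} there
is a constant $C$ such that
\begin{equation}\label{E:izumi}
v(\fm)\ord(a)\le v(a)\le C\ord(a)\qquad(a\in\hS).
\end{equation}
The \emph{$j$-th preimages} of $v$ are the valuations $w$ of $\Frac\hS$ with $w\circ\ph^j=v$. They are
the extensions of $v$ along the finite field extension $\ph^j$, and they are centered at $\fm$.

\begin{lemma}\label{L:key}
There is $c>0$, depending only on $v$, with the following property. If $a\in\hS$ satisfies
$w(a)\ge\eps>0$ for every $j$-th preimage $w$ of $v$, then $\ord(a)\ge c\,\eps\,\nu_j$.
\end{lemma}

\begin{proof}
Let $a^N+\ph^j(c_1)a^{N-1}+\dots+\ph^j(c_N)=0$ be the minimal equation of $a$ over
$\ph^j(\Frac\hS)$. The $c_i$ lie in $\hS$ by normality. Extend $v$ along $\ph^j$ to an algebraic
closure. The value of each root of the equation is $w(a)$ for some $j$-th preimage $w$, so
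$v(c_i)\ge i\eps$. By \eqref{E:izumi} we get $\ord(c_i)\ge i\eps/C$, hence
$v(\ph^j(c_i))\ge i\,v(\fm)\nu_j\eps/C$. Applying $v$ to the equation gives
$v(a)\ge v(\fm)\nu_j\eps/C$, and we conclude with \eqref{E:izumi}.
\end{proof}

\begin{lemma}\label{L:tame}
Let $\xi,\eta$ be derivations of $\Frac\hS$ with $\eta\circ\ph^j=\ph^j\circ\xi$, and let $\eps\ge0$.
If $v(\xi a)\ge v(a)+\eps$ for all $a$, then $w(\eta a)\ge w(a)+\eps$ for all $a$ and every $j$-th
preimage $w$ of $v$.
\end{lemma}

\begin{proof}
The inequality for $\eta$ holds on $\ph^j(\Frac\hS)$, hence on the completion $F$ of this field. The
derivation extends uniquely to finite extensions of $F$. As the residue characteristic is zero, the
completion of $(\Frac\hS,w)$ is contained in a field $F'(\tau)$, where $F'/F$ is finite and unramified
and $\tau^e=t$ is a uniformizer of $F$.

The ring of integers of $F'$ is generated over that of $F$ by a root $b$ of a monic polynomial $P$
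such that $P'(b)$ is a unit. Differentiating $P(b)=0$ gives $w(\eta b)\ge\eps$. Thus
$w(\eta a)\ge\eps$ for every integer $a$ of $F'$. The inequality $w(\eta a/a)\ge\eps$ then holds for
the units and for $t$, hence on all of $F'$. It holds for $\tau$ because
$\eta\tau/\tau=\eta t/(et)$. Finally $w(\sum_{i<e}a_i\tau^i)=\min w(a_i\tau^i)$ for $a_i\in F'$, so
the inequality holds on $F'(\tau)$.
\end{proof}

\section{The effect of finite maps on distributions}\label{S:effect}

Here $X$ is either $(\C^n,0)$ or a projective manifold of dimension $n$, and $f:X\to X$ is a finite
surjective map preserving a distribution $\cD$. We abbreviate $N^*\cD$ to $N^*$, and we write $M$ for
the dual of $T\cD$. The sheaf $M$ is the reflexive hull of $\Omega^1/N^*$. Since $f$ is flat, $\ph=f^*$
acts on $M$.

\subsection{Ramification}\label{S:ramif}
Let $\Sigma'$ be a prime divisor and $\Sigma=f(\Sigma')$. Near a general point of $\Sigma'$ and near
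its image there are coordinates in which both divisors are $\{t=0\}$ and
\begin{equation}\label{E:local}
f(t,y)=(t^e,y).
\end{equation}
In particular the Jacobian of $f$ vanishes to order $e-1$ along $\Sigma'$, and $\ph$ sends a basis of
$\Omega^1(\log\Sigma)$ to a basis of $\Omega^1(\log\Sigma')$.

\begin{lemma}\label{L:dicho}
At the generic point of $\Sigma'$, at least one of the natural maps $f^*N^*\to N^*$ and $f^*M\to M$
is an isomorphism.
\end{lemma}

\begin{proof}
At general points of $\Sigma$ and $\Sigma'$ the sheaf $N^*$ is a subbundle of $\Omega^1$ with quotient
$M$. So the Jacobian is the product of the determinants of the two maps. On cotangent spaces, the
kernel of the pull-back by \eqref{E:local} is contained in $\C\,dt$. If $dt$ is not in the fibre of
$N^*$ at a general point of $\Sigma$, the first map is therefore an isomorphism. Otherwise a basis of
$N^*$ contains a form $dt+t\beta$, whose pull-back is divisible by $t^{e-1}$. The first determinant
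then vanishes to order at least $e-1$, and the second one is a unit.
\end{proof}

\subsection{The trace and the freeness of the tangent sheaf}
Let $q$ be the rank of $N^*$. The saturation $\det N^*$ of $\bigwedge^qN^*$ in $\Omega^q$ is
invertible. Denote by $\omega$ a local generator, and by $I\ne0$ the ideal sheaf generated by the
coefficients of $\omega$. The zero set of $I$ has codimension at least two, and outside it $\cD$ is a
subbundle.

\begin{prop}\label{P:trace}
Suppose $M$ is not locally free. After replacing $f$ by an iterate, there is an irreducible
subvariety $Z$ with $f^{-1}(Z)=Z$ such that the local ring $(A,P)$ of $X$ along $Z$ satisfies
\[
IA\subset\ph^j(P)A\qquad\text{for all }j\ge1 .
\]
\end{prop}

\begin{proof}
Let $\cL\subset\Omega^{q+1}$ be the sheaf of holomorphic forms which can be written
$\omega\wedge\beta$ with $\beta$ a meromorphic $1$-form. The map $s\mapsto\omega\wedge s$ identifies
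$M$ locally with $\cL$, since both sheaves are reflexive and they agree outside the zero set of $I$.
We have $\ph(\omega)=h\omega$ with $h$ holomorphic, and therefore
\begin{equation}\label{E:twist}
\ph(\omega\wedge s)=h\,\omega\wedge\ph(s).
\end{equation}
A finite map between manifolds of the same dimension has a trace $\Tr$, given by summation over the
fibres, which sends holomorphic forms to holomorphic forms~\cite{Gr}. It satisfies
$\Tr(\ph(\alpha)\wedge\beta)=\alpha\wedge\Tr\beta$, and $\Tr\circ\ph$ is multiplication by the degree.
The identity $\Tr(\omega\wedge\beta)=\omega\wedge\Tr(\beta/h)$ shows that $\Tr$ preserves $\cL$.

Apply this first to the analytic germ of $f$ at a point $p'$, with image $p$. It shows that $\cL_p$ is
a direct summand of $\cL_{p'}$ as an $\cO_p$-module. As $\cO_{p'}$ is free over $\cO_p$, if $M$ is free
at $p'$ then it is free at $p$. So the locus where $M$ is not free contains its own preimage. Let
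$Z_1,\dots,Z_k$ be its components of maximal dimension. Every component of $f^{-1}(Z_i)$ maps onto
$Z_i$ and is one of the $Z_{i'}$. Hence $f^{-1}$ permutes the $Z_i$, as in~\cite{BH2}, and after
iteration $Z=Z_1$ satisfies $f^{-1}(Z)=Z$. Note that $IA\subset P$.

Now $\ph$ is a finite local endomorphism of the regular local ring $A$, and both $\ph$ and $\Tr$ act
on $\cL_P\simeq M_P$. Since $\ph(P)A$ is $P$-primary, they also act on the local cohomology modules
$H^i_P(\cL_P)$. The relation $\Tr\circ\ph=\deg f$ shows that $\ph$ is injective on these modules. For
$i<\dim A$ they have finite length by local duality, because $M_P$ is locally free on the punctured
spectrum of $A$.

By \eqref{E:twist}, the action of $\ph^j$ on $\cL_P$ is the action of $\ph^j$ on $M_P$ followed by
multiplication by $h_j=h\,\ph(h)\cdots\ph^{j-1}(h)$. Suppose that $h\in P$. Then $h_j\in P^j$ kills
$H^i_P(\cL_P)$ for $i<\dim A$ and $j$ large, so these modules vanish. Thus $M_P$ has maximal depth and
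is free, contrary to the choice of $Z$.

So $h$ and $h_j$ are units of $A$. The coefficients of $\ph^j(\omega)=h_j\omega$ lie in
$\ph^j(IA)A\subset\ph^j(P)A$, and the proposition follows.
\end{proof}

\begin{cor}\label{C:free}
If a distribution $\cD$ on $(\C^n,0)$ is preserved by a finite superattracting germ, then $M$ and
$T\cD$ are free.
\end{cor}

\begin{proof}
If not, let $Z$ be given by Proposition~\ref{P:trace}, and let $\mathfrak p\subset R$ be its ideal. By
flatness the associated primes of $\ph^j(\mathfrak p)R$ lie over $\mathfrak p$, so this ideal is
$\mathfrak p$-primary. Hence $I\subset\ph^j(\mathfrak p)R\subset\fm^{\nu_j}$ for all $j$, which is
absurd. So $M$ is free, and so is its dual $T\cD$.
\end{proof}

\section{Stable vector fields}\label{S:fields}

We return to a finite superattracting self-map $f$ of a normal germ $(Y,0)$. A formal vector field is
a $\C$-derivation of $\hS$. We call it \emph{stable} if it belongs to a finite dimensional space $\fl$
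of formal vector fields which has a linear automorphism $\theta$ such that
\[
\xi\circ\ph=\ph\circ\theta(\xi)\qquad(\xi\in\fl).
\]
Geometrically, $f$ maps $\xi$ to $\theta(\xi)$. As $\ph$ is injective, $\theta(\xi)$ is determined by
$\xi$. The sum of two such spaces is again one, and so is the span of their brackets. Hence the stable
vector fields form a Lie algebra $\fa$, and $\theta$ is an automorphism of $\fa$.

\begin{prop}\label{P:torus}
The Lie algebra $\fa$ is abelian, and $\dim\fa\le\dim Y$.
\begin{enumerate}
\item There are minimal generators $y_1,\dots,y_N$ of $\fm\subset\hS$ and weights $\chi_i\in\fa^*$ such
that $\xi y_i=\chi_i(\xi)y_i$ for all $\xi\in\fa$.
\item The group $\Lambda$ generated by the $\chi_i$ satisfies $\fa=\Hom(\Lambda,\C)$ and
$\theta^*\Lambda\subset\Lambda$.
\item If all elements of $\fa$ converge, the $y_i$ can be chosen in $S$. This is always the case when
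$Y$ is smooth.
\end{enumerate}
\end{prop}

The proof rests on two lemmas.

\subsection{Linear parts}

\begin{lemma}\label{L:nilp}
A stable vector field $\xi$ preserves $\fm$. If $\xi\ne0$, its action on $\fm/\fm^2$ is not nilpotent.
\end{lemma}

\begin{proof}
Let $\fl$ be a space as above containing $\xi$. For $a\in\fm$, $\eta\in\fl$ and $j$ large, we have
$\ph^j(\theta^j(\eta)a)=\eta(\ph^ja)\in\eta(\fm^2)\subset\fm$. Taking $\eta=\theta^{-j}(\xi)$ proves the
first claim.

Suppose that $\xi$ is nilpotent on $\fm/\fm^2$. Choose minimal generators $z_1,\dots,z_N$ of $\fm$ with
$\xi z_i\in\C z_{i+1}+\dots+\C z_N+\fm^2$, and give $z_i$ the weight $N+i$. The ideals $F^k$ generated
by the monomials of weight at least $k$ satisfy $\xi(F^k)\subset F^{k+1}$. We claim that there are a
divisorial valuation $v$ centered at $\fm$ and $\eps>0$ such that
\begin{equation}\label{E:gain}
v(\xi a)\ge v(a)+\eps\qquad\text{for all }a\in\Frac\hS .
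\end{equation}
When $Y$ is smooth, the monomial valuation with these weights will do. In general, put $\xi t=0$. The
derivation $\partial=t^{-1}\xi$ preserves the Rees algebra $\bigoplus_{k\in\Z}F^kt^{-k}$, and hence its
normalization, by a theorem of Seidenberg~\cite{Se}. Let $v$ be the order of vanishing along a component
of $\{t=0\}$ in this normalization. Its restriction to $\Frac\hS$ is a Rees valuation of the
filtration, so it is divisorial and centered at $\fm$. The derivation $\partial$ preserves the
valuation ring of $v$. Writing $t$ as a unit times a power of a uniformizer $\tau$, we deduce from
$\partial t=0$ that $v(\partial\tau/\tau)\ge0$. Hence $v(\partial a)\ge v(a)$ for all $a$, which is
\eqref{E:gain} with $\eps=v(t)$.

The vector field $\eta_j=\theta^{-j}(\xi)$ satisfies $\eta_j\circ\ph^j=\ph^j\circ\xi$. By
Lemma~\ref{L:tame}, $w(\eta_jz_i)\ge\eps$ for every $j$-th preimage $w$ of $v$. By Lemma~\ref{L:key},
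$\ord(\eta_jz_i)\to\infty$ for all $i$. But the non-zero elements of the finite dimensional space $\fl$
vanish to bounded order. So $\eta_j=0$ for $j$ large, and $\xi=0$.
\end{proof}

\subsection{Convergence}
The following is a majorant estimate of the kind used for Mahler equations.

\begin{lemma}\label{L:conv}
Assume $Y=\C^n$ and $\ph(\fm)\subset\fm^2$. Let $J\in R\setminus\{0\}$, and let $A$ be a square matrix
over $R$. Every formal vector solution of $Jy=A\,\ph(y)$ converges.
\end{lemma}

\begin{proof}
Let $d=\ord J$. After a linear change of coordinates and division by a constant, $J=z_n^d-J_1$, where
$J_1\in\fm^d$ does not contain the monomial $z_n^d$. Put $\|\sum a_\alpha z^\alpha\|=\sum|a_\alpha|\rho^\alpha$
with $\rho=(\kappa t,\dots,\kappa t,t)$. Choosing first $\kappa\in(0,1)$ and then $t>0$ small, we obtain
$\|J_1\|\le t^d/4$, $\|A\|<\infty$, and $\|f_i\|\le\kappa t/2$ for each component of $f$. In particular
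$\|\ph(a)\|\le2^{-k}\|a\|$ for $a\in\fm^k$.

Let $Q$ be the linear operator which divides a monomial by $z_n^d$ when this is possible, and kills it
otherwise. Then $\|Qa\|\le t^{-d}\|a\|$, and the equation gives
\[
y=Q(J_1y)+Q(A\,\ph(y)).
\]
For $k\ge d$, the $k$-jet of the right hand side only depends on the $k$-jet $y_k$ of $y$. Fix
$k_0\ge d$ with $t^{-d}\|A\|2^{-k_0}\le1/4$. For $k\ge k_0$ we get
\[
\|y_k\|\le\tfrac14\|y_k\|+\tfrac14\|y_k-y_{k_0}\|+t^{-d}\|A\|\,\|y_{k_0}\|
\le\tfrac12\|y_k\|+t^{-d}\|A\|\,\|y_{k_0}\| .
\]
So $\|y_k\|$ is bounded, and $y$ converges.
\end{proof}

\subsection{Proof of Proposition~\ref{P:torus}}
By Lemma~\ref{L:nilp}, $\fa$ embeds in $\mathfrak{gl}(\fm/\fm^2)$ as a subalgebra without non-zero
nilpotent elements. Such a subalgebra has no Levi factor, so it is solvable. Its derived algebra
consists of nilpotent elements by Lie's theorem, so it is abelian.

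For $\xi\in\fa$, the nilpotent parts of $\xi$ on the algebras $\hS/\fm^k$ define a formal vector field
$\xi_{\rm nil}$. It depends linearly on $\xi$ because $\fa$ is abelian. A linear map intertwining two
endomorphisms intertwines their nilpotent parts, so
$\xi_{\rm nil}\circ\ph=\ph\circ\theta(\xi)_{\rm nil}$. Hence the $\xi_{\rm nil}$ are stable, and they
vanish by Lemma~\ref{L:nilp}. Thus $\fa$ is diagonalizable on each $\hS/\fm^k$. Lifting an eigenbasis
of $\fm/\fm^2$ step by step gives (1).

The algebras $\hS/\fm^k$ are graded by $\Lambda$. If $a$ has weight $\chi$, then $\ph(a)$ has weight
$\theta^*\chi$. Since $\ph(y_i)\ne0$, it follows that $\theta^*\Lambda\subset\Lambda$. Each
$\lambda\in\Hom(\Lambda,\C)$ defines a formal vector field $\eta_\lambda$, which multiplies functions of
weight $\chi$ by $\lambda(\chi)$. Every element of $\fa$ is of this form. Conversely
$\eta_\lambda\circ\ph=\ph\circ\eta_{\lambda\circ\theta^*}$, and $\lambda\mapsto\lambda\circ\theta^*$ is
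bijective because $\theta^*$ is injective on $\Lambda$. So all the $\eta_\lambda$ are stable, which
proves (2). Evaluating on functions $y_i$ whose weights form a basis of $\Lambda\otimes\Q$, we see that
a basis of $\fa$ remains independent over $\Frac\hS$. Hence $\dim\fa\le\dim Y$.

Assume that the elements of $\fa$ converge. For $\lambda\in\Hom(\Lambda,\Z)$, the flow of $\eta_\lambda$
at time $2\pi\sqrt{-1}$ fixes every $y_i$, so it is the identity. These flows therefore define a
holomorphic action of a compact torus near $0$. Take an element of $S$ congruent to $y_i$ modulo
$\fm^2$, and average it against the character $\chi_i$. The result is a convergent function of weight
$\chi_i$ which can replace $y_i$.

Finally let $Y$ be smooth. Replacing $f$ by an iterate does not change $\fa$, so we may assume
$\ph(\fm)\subset\fm^2$. Multiply the relations $Df\cdot\xi=\theta(\xi)\circ f$, for $\xi$ in a basis of
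$\fa$, by the adjugate matrix of $Df$. We obtain a system as in Lemma~\ref{L:conv} with $J=\det Df$, so
the elements of $\fa$ converge. \qed

\section{Invariant distributions}\label{S:A}

This section contains the proof of Theorem~\ref{T:A}. Let $f$ be a finite superattracting germ of
$(\C^n,0)$ preserving $\cD$. By Corollary~\ref{C:free}, the module $M$ is free.

\subsection{When is an invariant distribution regular?}

\begin{prop}\label{P:regular}
If $\ph$ is nilpotent on $M/\fm M$, then $\cD$ is a regular foliation.
\end{prop}

\begin{proof}
Choose $j_0$ with $\ph^{j_0}(M)\subset\fm M$. For $j\ge j_0$ we then have
\begin{equation}\label{E:contract}
\ph^j(M)\subset\ph^{j-j_0}(\fm)M .
\end{equation}

Suppose first that $\cD$ is singular. Then some $\xi\in T\cD\setminus\fm T\cD$ vanishes at $0$. Pick
$s\in M$ with $\langle s,\xi\rangle=1$. Pick also $b\in R\setminus\{0\}$ such that $bM$ lies in the
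image of $\Omega^1$, and $k$ such that $\fm^k\subset\ph^{j_0}(\fm)R$. Let $\xi_j$ be the meromorphic
vector field with $\xi_j\circ\ph^j=\ph^j\circ\xi$. It is tangent to $\cD$, and
$\langle\ph^js,\xi_j\rangle=1$. By \eqref{E:contract}, $b\,\ph^j(s)$ is the image of a form
$\sum a_i\,dz_i$ with $a_i\in\ph^{j-j_0}(\fm)R$. Therefore
\[
b=\sum a_i\,\xi_j(z_i).
\]
Let $w$ be a $j$-th preimage of the valuation $\ord$. Since $\xi(0)=0$, we have
$\ord(\xi a)\ge\ord(a)$ for all $a$, and Lemma~\ref{L:tame} gives $w(\xi_jz_i)\ge0$. Since
$a_i^k\in\ph^j(\fm)R$, we also have $w(a_i)\ge1/k$. Thus $w(b)\ge1/k$ for all such $w$. For $j$ large
this contradicts Lemma~\ref{L:key}. So $\cD$ is regular.

The obstruction to integrability is the $R$-linear map $\kappa:N^*\to\bigwedge^2M$ which sends $\alpha$
to the restriction of $d\alpha$ to $\cD$. It commutes with $\ph$. Suppose that it has rank $e\ge1$. The
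image of $\bigwedge^e\kappa$ can be written $\mathfrak c\,\sigma$, where $\mathfrak c\ne0$ is an ideal
and $\sigma\in\bigwedge^e(\bigwedge^2M)$ has coprime coefficients. Then $\ph^j(\sigma)=b_j\sigma$ with
$b_j\in R$, and $\ord(b_j)\to\infty$ by \eqref{E:contract}.

Fix a non-zero $c\in\mathfrak c$, and apply Lemma~\ref{L:dicho} to $f^j$ at a prime divisor $\Sigma'$.
If $\ph^j(M)$ generates $M$ along $\Sigma'$, then $b_j$ does not vanish on $\Sigma'$. Otherwise
$\ph^j(N^*)$ generates $N^*$ along $\Sigma'$. In that case $b_j\ph^j(\mathfrak c)$ and $\mathfrak c$
generate the same ideal along $\Sigma'$, so $\ord_{\Sigma'}(b_j)\le\ord_{\Sigma'}(c)$. It follows that
$b_j$ divides $c$ for all $j$, which is impossible. Hence $\kappa=0$ and $\cD$ is integrable.
\end{proof}

\subsection{Proof of Theorem~\ref{T:A}}
A toric foliation is preserved by the map which squares all the coordinates in \eqref{E:toric}. We
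prove the converse.

Let $V\subset M$ be given by Lemma~\ref{L:stable}, and let $s_1,\dots,s_l$ be a basis of $V$. Write
$\ph(s_a)=\sum_cB_{ca}s_c$, where $B$ is an invertible constant matrix. Complete the $s_a$ to a basis of
$M$, and let $\xi_1,\dots,\xi_r$ be the dual basis of $T\cD$. The annihilator of $V$ is the direct
summand $T\cU$ of $T\cD$ generated by $\xi_{l+1},\dots,\xi_r$.

If $l<r$, it defines a distribution $\cU$. The dual of $T\cU$ is $M/RV$, and $N^*\cU$ is the kernel of
$\Omega^1\to M/RV$. So $f$ preserves $\cU$, and Proposition~\ref{P:regular} shows that $\cU$ is a regular
foliation. In all cases we can thus choose coordinates $(x,u)\in\C^m\times\C^{n-m}$ in which $T\cU$ is
generated by the $\partial/\partial u_i$. The invariance of $\cU$ means that
\[
f(x,u)=(g(x),\psi(x,u)).
\]
The germ $g$ is superattracting. It is finite because its components are part of a system of parameters
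of $R$.

We claim that the functions $\xi_a(x_i)$, $a\le l$, do not depend on $u$. The image in $M$ of the
differential of a function $\gamma(x)$ is $\sum_{a\le l}\xi_a(\gamma)s_a$. Write $f^j=(g^j,\psi_j)$,
apply $\ph^j$ to the image of $dx_i$, and compare the coefficients of $s_c$. We find
\begin{equation}\label{E:project}
\sum_{b=1}^m\frac{\partial g^j_i}{\partial x_b}\,\xi_c(x_b)
=\sum_{a\le l}(B^j)_{ca}\,\ph^j\big(\xi_a(x_i)\big)\qquad(c\le l).
\end{equation}
The map $(x,u)\mapsto(x,\psi_j(x,u))$ is finite, since $f^j$ factors through it. Let $R_j\subset R$ be
the ring of functions obtained by pull-back under this map. It is normal, $R$ is integral over it, and
it contains both $\C\{x\}$ and $\ph^j(R)$. By \eqref{E:project} and Cramer's rule, $\xi_c(x_b)$ lies in
$\Frac(R_j)\cap R=R_j$. But $R_j\subset\C\{x\}+\fm^{\nu_j}$, and letting $j\to\infty$ proves the claim.

After subtracting elements of $T\cU$, we may therefore assume that $\xi_1,\dots,\xi_l$ are vector fields
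on $(\C^m,0)$. Equation \eqref{E:project} with $j=1$ then says that they are stable for $g$. By
Proposition~\ref{P:torus} they become diagonal and linear after an analytic change of the coordinates
$x$. This gives \eqref{E:toric}.

In these coordinates $x_i$ has weight $\chi_i$, and the $i$-th component of $g$ has weight
$\theta^*\chi_i$. The torus $\T=\Hom(\Lambda,\C^*)$ embeds in $(\C^*)^m$ by means of the $\chi_i$, and its
Lie algebra is $\fa$. The injective endomorphism $\theta^*$ of $\Lambda$ induces an isogeny $\vartheta$ of
$\T$ such that $g(t\cdot x)=\vartheta(t)\cdot g(x)$. \qed

\begin{proof}[Proof of Corollary~\ref{C:B}]
The vector field $\xi$ generates the tangent module of its foliation, and it vanishes at $0$. So the
basis \eqref{E:toric} consists of a single diagonal linear vector field.
\end{proof}

\section{Invariant webs}\label{S:C}

We now turn to Theorem~\ref{T:C}. The plan is to construct a finite cover of $(\C^n,0)$ which carries $n$
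independent stable vector fields.

\subsection{Splitting the web}
Let $L/K$ be the finite Galois extension generated by the ratios of the coefficients of the linear
factors of $\varpi$. Extend $\ph$ to an embedding of $L$ into an algebraic closure of $K$. As $\ph(\varpi)$
is proportional to $\varpi$, the map $\ph$ permutes the factors up to proportionality. It follows that
$\ph(L)\subset L$ and $L=K\cdot\ph(L)$. Replacing $f$ by an iterate, we assume that each factor is fixed
up to proportionality.

A \emph{frame} is a basis $(\alpha_1,\dots,\alpha_n)$ of $\Omega^1\otimes L$ such that
$\alpha_1,\dots,\alpha_n$ and $\alpha_1+\dots+\alpha_n$ are proportional to factors of $\varpi$. Frames
exist because $\cW$ is non-degenerate. Up to a common factor in $L^*$ they form a finite set $\Theta$,
which is permuted by the Galois group. Since $\ph$ fixes the $n+1$ directions of a frame, it acts on the
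frame as a homothety:
\begin{equation}\label{E:homothety}
\ph(\alpha_i)=b\,\alpha_i\quad(1\le i\le n),\qquad b\in L^* .
\end{equation}

\subsection{An invariant pluricanonical form}

\begin{lemma}\label{L:form}
There are an integer $p\ge1$ and a non-zero meromorphic section $\tau$ of $(\Omega^n)^{\otimes p}$ on
$(\C^n,0)$ such that $\ph(\tau)=c\,\tau$ with $c\in\C^*$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a prime divisor of $(\C^n,0)$, and let $w$ be an extension of $\ord_\Sigma$ to $L$. For
$\alpha\in\Omega^i\otimes L$, let $\lambda_w(\alpha)$ be the least value of $w$ on the coefficients of
$\alpha$ in a basis of $\Omega^i(\log\Sigma)$ at the generic point of $\Sigma$. Put
\[
\rho(\Sigma)=\frac1{\#\Theta}\sum_{\alpha\in\Theta}
\Big(\lambda_w(\alpha_1\wedge\dots\wedge\alpha_n)-n\min_i\lambda_w(\alpha_i)\Big)\in\Q .
\]
Each term is unchanged when the frame is rescaled. The sum does not depend on $w$, since the Galois group
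permutes $\Theta$ and acts transitively on the extensions of $\ord_\Sigma$.

Fix a representative of each frame. For all but finitely many $\Sigma$, each of them is a basis of
$\Omega^1$ over the valuation ring of $w$. Then $\lambda_w(\alpha_1\wedge\dots\wedge\alpha_n)=1$, and
$\min\lambda_w(\alpha_i)=0$ because $n\ge2$. So $\rho(\Sigma)=1$ for almost all $\Sigma$, and
\[
\Delta=\sum_\Sigma(1-\rho(\Sigma))\,\Sigma
\]
is a $\Q$-divisor.

Suppose that $f$ maps $\Sigma'$ to $\Sigma$ with ramification index $e$, and let $w'$ extend
$\ord_{\Sigma'}$. Then $w=e^{-1}w'\circ\ph$ extends $\ord_\Sigma$, and
$\lambda_{w'}(\ph\alpha)=e\,\lambda_w(\alpha)$ by \S\ref{S:ramif}. Together with \eqref{E:homothety} this
gives $\rho(\Sigma')=e\,\rho(\Sigma)$. So the coefficient of $\Sigma'$ in $f^*\Delta-\Delta$ is $e-1$,
that is,
\[
\divi(\det Df)=f^*\Delta-\Delta .
\]
Choose $p\ge1$ and $a\in K$ with $\divi(a)=p\Delta$, and put
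$\tau=a^{-1}(dz_1\wedge\dots\wedge dz_n)^{\otimes p}$. Then $\ph(\tau)/\tau$ is a unit. By
Lemma~\ref{L:stable} applied to the module $R\tau$, we can multiply $\tau$ by a unit so that this ratio
becomes constant.
\end{proof}

\subsection{Proof of Theorem~\ref{T:C}}
Fix a frame, and choose $\gamma$ algebraic over $L$ with
$(\gamma^n\alpha_1\wedge\dots\wedge\alpha_n)^{\otimes p}=\tau$. Put $L'=L(\gamma)$ and
$\beta_i=\gamma\alpha_i$. Any extension of $\ph$ to $L'$ satisfies $\ph(\gamma)^{np}=c\,(\gamma/b)^{np}$.
Hence $\ph(\gamma)=\ell\gamma/b$ for some $\ell\in\C^*$, and
\[
\ph(L')\subset L',\qquad L'=K\cdot\ph(L'),\qquad\ph(\beta_i)=\ell\,\beta_i .
\]
In particular $\ph$ sends a basis of $L'$ over $K$ to a basis. So for $y\in L'$, the characteristic
polynomial of $\ph(y)$ over $K$ is obtained by applying $\ph$ to that of $y$.

The integral closure $S$ of $R$ in $L'$ is the local ring of a normal germ $(Y,0)$ with a finite map
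$\pi$ to $(\C^n,0)$. The endomorphism $\ph$ of $S$ defines a finite lift $\hat f$ of $f$ to $Y$. If
$a\in S$ vanishes at $0$, so do the non-leading coefficients of its characteristic polynomial. Hence
$\ph^j(a)^{[L':K]}$ has order at least $\nu_j$, and $\ord\ph^j(a)\to\infty$ by \eqref{E:izumi}. Thus
$\hat f$ is superattracting.

Let $\xi_1,\dots,\xi_n$ be the derivations of $L'$ dual to the $\beta_i$. They satisfy
$\xi_i\circ\ph=\ell\,\ph\circ\xi_i$. We claim that they preserve $S$. As $S$ is finite over $R$, there is
$b_0\in R\setminus\{0\}$ with $b_0\xi_i(S)\subset S$. For $a\in S$ and $y=\xi_i(a)$ we get
\[
b_0\,\ph^j(y)=\ell^{-j}b_0\,\xi_i(\ph^ja)\in S .
\]
So the coefficients $c_k$ of the characteristic polynomial of $y$ satisfy $b_0^k\ph^j(c_k)\in R$ for all
$j$. By Lemma~\ref{L:poles} they lie in $R$, and $y\in S$ as claimed.

The $\xi_i$ are therefore stable, with $\theta=\ell\cdot\mathrm{id}$. We apply Proposition~\ref{P:torus}.
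Since $\dim\fa\le n$, the $\xi_i$ form a basis of $\fa$. So all elements of $\fa$ converge, and we obtain
generators $y_i\in S$ of the maximal ideal whose weights $\chi_i$ generate a lattice $\Lambda$ of rank
$n$. As $\Lambda\otimes\C=\fa^*$ and $\ell\Lambda\subset\Lambda$, the number $\ell$ is an integer.

An element of $L'$ of weight zero has zero differential, so it is constant. After rescaling the $y_i$ we
may thus assume that $\prod y_i^{a_i}=1$ whenever $\sum a_i\chi_i=0$ with $a_i\in\Z$. Then
$\chi_i\mapsto y_i$ extends to a homomorphism $\chi\mapsto y^\chi$ from $\Lambda$ to $L'^*$. The cone
$\sigma\subset\Lambda\otimes\R$ spanned by the $\chi_i$ contains no line, because the $y_i$ vanish at $0$.
For $\chi\in\sigma\cap\Lambda$ we have $y^\chi\in S$ by normality. These functions map $(Y,0)$ to the germ
of the toric variety $\operatorname{Spec}\C[\sigma\cap\Lambda]$ at its fixed point. This map is an
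embedding since the $y_i$ generate the maximal ideal. Both germs are normal of dimension $n$, so it is an
isomorphism.

The function $\ph(y^\chi)$ has weight $\ell\chi$, so $\ph(y^\chi)=c(\chi)\,y^{\ell\chi}$ for a character
$c$ of $\Lambda$. As $\hat f$ is holomorphic and superattracting, $\ell\ge2$. Multiplying the $y^\chi$ by
an $(\ell-1)$-th root of $c$, we obtain $\hat f=[\ell]$.

The forms $\beta_i$ are dual to a basis of the Lie algebra of the torus, so they are torus-invariant. Any
factor of $\varpi$ is proportional to a form $\sum a_i\beta_i$ with $a_i\in L'$ and some $a_i$ equal to
$1$. Since $\ph$ fixes its direction, $\ph(a_i)=a_i$ for all $i$. By Lemma~\ref{L:poles} the
characteristic polynomial of $a_i$ has constant coefficients, so $a_i$ is constant. \qed

\section{Int-amplified endomorphisms}\label{S:D}

It remains to prove Theorem~\ref{T:D}. Let $n=\dim X$ and $\delta=\deg f$. The map $f$ is finite since
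$f^*H$ is ample. Preimages of valuations of $\C(X)$ are defined as in Section~\ref{S:basics}.

\subsection{Preimages of valuations}
The following lemma takes the place of Lemma~\ref{L:key}.

\begin{lemma}\label{L:global}
Let $v$ be a divisorial valuation, $G$ an effective Cartier divisor on $X$, and $\eps>0$. For all large
$j$, some $j$-th preimage $w$ of $v$ satisfies $w(G)<\eps$.
\end{lemma}

\begin{proof}
Choose $q>1$ and $c>0$ such that $f^*H-qH$ and $cH-G$ are ample. Then $(f^j)^*H-q^jH$ is nef. Let $G_j$ be
the norm of $G$ under $f^j$. It is an effective Cartier divisor with associated cycle $f^j_*G$, and
\[
G_j\cdot H^{n-1}=G\cdot\big((f^j)^*H\big)^{n-1}\le c\,q^{-j}\big((f^j)^*H\big)^n=c\,q^{-j}\delta^jH^n .
\]
The form $D\mapsto D\cdot H^{n-1}$ is positive on non-zero pseudo-effective classes. Hence
$\delta^{-j}G_j$ tends to $0$ in the real N\'eron-Severi space of $X$.

We may assume $v=\ord_E$ for a prime divisor $E$ on a resolution $\mu:X'\to X$. If $w(G)\ge\eps$ for all
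$j$-th preimages $w$, then $v(G_j)\ge\eps\delta^j$, so $\delta^{-j}\mu^*G_j-\eps E$ is effective. If this
happened for infinitely many $j$, the class $-E$ would be pseudo-effective, which is absurd.
\end{proof}

\subsection{Proof of Theorem~\ref{T:D}}
Let $r$ be the rank of $\cD$, and suppose that $mK_\cD$ is Cartier, with $m\ge1$. For a prime divisor $E$
on a resolution of $X$, let $M_E$ be the image of $\Omega^1(\log E)$ in the space of rational $1$-forms
along $\cD$. It is a lattice over the local ring of $E$. Its determinant is generated by a local generator
of the canonical sheaf of the distribution, divided by the $\iota(E)$-th power of an equation of $E$.

For a rational section $\sigma$ of $\cO(mK_\cD)$ and $v=\ord_E$, let $\lambda_v(\sigma)$ be the order of
$\sigma$ with respect to $(\det M_E)^{\otimes m}$. We extend $\lambda_v$ to positive multiples of $v$ by
homogeneity. If $\sigma$ generates $\cO(mK_\cD)$ near the generic point of the center of $v$, then
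\[
\lambda_v(\sigma)=m\,\big(a(E)+\iota(E)\big).
\]
Let $w$ be a $j$-th preimage of $v$. On suitable models, $f^j$ has the local form \eqref{E:local} along the
two corresponding divisors. So it matches their logarithmic lattices, and
$\lambda_w(\ph^j\sigma)=\lambda_v(\sigma)$. Moreover $\ph^j\sigma$ is a regular section of $\cO(mK_\cD)$
wherever $\sigma\circ f^j$ is defined, as one checks in codimension one.

The natural map $(\Omega^r_X)^{\otimes m}\to\cO(mK_\cD)$ is generically surjective. Choose an effective
Cartier divisor $G$ such that its image contains $\cO(mK_\cD-G)$. K\"ahler differentials pull back to
regular forms on every resolution, so $\lambda_w(\ph^j\sigma)\ge-w(G)$. Therefore
\[
w(G)\ge-m\,\big(a(E)+\iota(E)\big)
\]
for all $j$ and all $j$-th preimages $w$ of $v$. Lemma~\ref{L:global} forces $a(E)+\iota(E)\ge0$. This
proves (1).

Now let $X$ be smooth, and suppose that $T\cD$ is not locally free. Then its dual $M$ is not locally free
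either. Replace $f$ by an iterate, and let $Z$ and $(A,P)$ be given by Proposition~\ref{P:trace}. Choose an
effective divisor $G$ whose local equation along $Z$ lies in $IA$, and let $v$ be the order of vanishing
along $Z$. Since $f^{-1}(Z)=Z$, every $j$-th preimage $w$ of $v$ has center $Z$. Hence
$w(G)\ge w(\ph^j(P))=v(P)=1$, which contradicts Lemma~\ref{L:global}. This proves (2). \qed

\section{Examples}\label{S:ex}

\subsection{Distributions}
Neither hypothesis on $f$ can be removed from Theorem~\ref{T:A}. The contracting automorphism
$(x,y,z)\mapsto(x/2,y/2,z/4)$ is finite and preserves the contact distribution $dz-y\,dx=0$. For
$P=xy(x+y)$, the dominant germ $f=(xP,yP)$ is superattracting but not finite. It satisfies $P\circ f=P^4$,
so it preserves the foliation $dP=0$, which is defined by a vector field with zero linear part.

The map $g$ in Theorem~\ref{T:A} need not be monomial, since every finite homogeneous map of degree at
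least two preserves the radial foliation. In Theorem~\ref{T:D} it is not enough that $f$ be non-invertible:
the endomorphism $(p,z)\mapsto(p,z^2)$ of $X\times\mathbb P^1$ preserves the pull-back of every
distribution on $X$.

\subsection{Webs}
Let $\pi:\C^n\to\C^n$ be given by the elementary symmetric functions. The power map $[\ell]$ descends to a
finite superattracting polynomial map $f$ with $f\circ\pi=\pi\circ[\ell]$. For generic
$\lambda_1,\dots,\lambda_n$, the product of the forms $\sum_i\lambda_{\sigma(i)}\,dx_i/x_i$ over all
permutations $\sigma$ descends to an $n!$-web preserved by $f$. This web is non-degenerate when $n\ge3$,
and so is the superposition of two such webs when $n=2$.

Non-degeneracy is needed in Theorem~\ref{T:C}. The map $(x,y)\mapsto(x^2,y^3)$ preserves the $2$-web
$dx\,dy$, and the orders of $\ph^j(x)$ and $\ph^j(y)$ grow at different exponential rates. This cannot
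happen for a finite quotient of a power map.

\end{document}
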